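\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbf Q}\newcommand{\C}{\mathbf C}\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}\newcommand{\TT}{\mathbf T}
\newcommand{\Fg}{\mathfrak g}\newcommand{\Ft}{\mathfrak t}\newcommand{\Fz}{\mathfrak z}
\newcommand{\FX}{\mathfrak X}\newcommand{\Fm}{\mathfrak m}
\newcommand{\CA}{\mathcal A}\newcommand{\CC}{\mathcal C}\newcommand{\CM}{\mathcal M}
\newcommand{\CP}{\mathcal P}\newcommand{\IC}{\mathcal{IC}}
\newcommand{\sB}{\mathsf B}\newcommand{\sC}{\mathsf C}\newcommand{\sI}{\mathsf I}
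\newcommand{\sF}{\mathsf F}
\newcommand{\HO}{\mathrm H}\newcommand{\mov}{\mathrm{mov}}\newcommand{\eu}{\mathrm{eu}}
\newcommand{\cms}{/\!\!/}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\vdim}{vdim}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Lie}{Lie}

\title{Generators and relations for BPS algebra sheaves of symplectic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give generators and relations for the BPS algebra sheaf of a $0$-shifted symplectic stack with a good moduli space. For stacks of objects in $2$-Calabi--Yau categories, Davison, Hennecart and Schlegel Mejia identified this sheaf with half of the enveloping algebra of a generalised Kac--Moody algebra. We remove the hypothesis that the stack comes from a category. The generators are canonical cuspidal sheaves, the product is replaced by Hall induction, and the relations are the linear relations among explicit rational functions built from the weights of the tangent complex. Consequences include (1) a freeness theorem for $G$-Higgs bundles and $G$-local systems in genus at least two, for every connected reductive group $G$, (2) a classification of the generators for Hamiltonian reductions by $\mathrm{SL}_2$, which contains infinite families with no counterpart for quivers, and (3) the presentation for $2$-Calabi--Yau categories, as a special case.
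\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we extend the generalised Kac--Moody description of BPS algebras from categories to symplectic stacks. Let $p\colon\FX\to\CM$ be the good moduli space of the stack of objects in a $2$-Calabi--Yau (2CY) Abelian category. The lowest perverse cohomology of $p_*\mathbb D\Q_\FX$ is an algebra under the Hall product, called the BPS algebra sheaf. Davison, Hennecart and Schlegel Mejia \cite[Theorem~1.1]{DHS23} proved that, after a sign twist, it is generated by certain intersection complexes, subject only to Serre relations.

The same perverse sheaf exists for any $0$-shifted symplectic stack with a good moduli space. Examples are the stacks of semistable $G$-Higgs bundles, $G$-character stacks of surfaces, and Hamiltonian reductions by arbitrary reductive groups. Such a stack has no direct sum map and no Cartan matrix, and its local models are not given by quivers. We show that the sheaf nevertheless has a presentation, with canonical generators and explicit relations.

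\subsection{Serre relations for a hyperplane arrangement}\label{ss:theta}
Let $F$ be a finite-dimensional $\Q$-vector space. Suppose given integers $m_\beta=m_{-\beta}$, almost all zero, indexed by the nonzero linear forms $\beta$ on $F$. Fix a finite arrangement of linear hyperplanes that contains $\ker\beta$ whenever $m_\beta\neq0$, and let $\Ch$ be its set of chambers. For $\sigma\in\Ch$, let $\Delta_\sigma$ be the set of forms with $m_\beta\ne0$ that are positive on $\sigma$. We define a rational function on $F$ by
\begin{equation}\label{eq:theta}
\vartheta_\sigma=\Big(\prod_{\beta\in\Delta_\sigma}\beta^{m_\beta}\Big)\sum_{\substack{J\subseteq\Delta_\sigma\\ J\text{ linearly independent}}}\ \prod_{\beta\in J}\frac{m_\beta}{\beta}.
\end{equation}
The empty set $J$ is included. Let $U$ be the $\Q$-span of these functions, and let $\vartheta\colon\Q[\Ch]\to U$ send $\sigma$ to $\vartheta_\sigma$. The kernel of $\vartheta$ will play the role of the Serre ideal.

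\subsection{The BPS algebra sheaf of a symplectic stack}\label{ss:main}
Let $\FX$ be a $0$-shifted symplectic derived Artin stack over $\C$ with affine diagonal and a good moduli space $p\colon\FX\to\CM$. As in \cite{BDIKP,HK}, we assume that $\FX$ has quasi-compact connected components and quasi-compact graded points. We set
\[
\CA_\FX=p_*\mathbb D\Q_\FX[-\vdim\FX],\qquad \CP_\FX={}^{\mathfrak p}\mathcal H^0(\CA_\FX).
\]
The complex $\CA_\FX$ has no negative perverse cohomology. We call $\CP_\FX$ the \emph{BPS algebra sheaf}.

Tuples of dimension vectors are replaced by the \emph{special faces} $(F,\alpha)$ of \cite{BHIK}. A face is a vector space $F$, the rational cocharacter space of a torus $S$, together with a component $\FX_\alpha$ of $\mathrm{Map}(\mathrm BS,\FX)$. It is special if $F$ acts faithfully and cannot be enlarged without changing $\FX_\alpha$. The stack $\FX_\alpha$ is again symplectic, and its good moduli space has a finite map $g_\alpha\colon\CM_\alpha\to\CM$.

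The $F$-weights of the tangent complex of $\FX$ along $\FX_\alpha$ cut out an arrangement in $F$, with set of chambers $\Ch_\alpha$. Let $m_\beta$ be the virtual rank of the weight $\beta$ part of this complex. Then \S\ref{ss:theta} gives a quotient $U_\alpha$ of $\Q[\Ch_\alpha]$, equivariant for the finite group $\Aut(\alpha)$. Each chamber determines a component of the stack of filtered points, with a quasi-smooth map to $\FX_\alpha$ and a proper map to $\FX$. Virtual pullback \cite{Kh} and pushforward define the \emph{Hall induction} $g_{\alpha*}\CP_{\FX_\alpha}\to\CP_\FX$ for this chamber.

In \S\ref{ss:cuspsheaf} we define the \emph{cuspidal subsheaf} $\CC_\alpha\subseteq\CP_{\FX_\alpha}$. It is a canonical complement to the sum of the images of the Hall inductions from larger faces. Our main theorem is proved in \S\ref{s:global}.

\begin{theorem}\label{thm:main}
The perverse sheaf $\CP_\FX$ is semisimple. The morphism defined by Hall induction,
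\[
\Upsilon\colon\bigoplus_{(F,\alpha)}\big(g_{\alpha*}\CC_\alpha\otimes\Q[\Ch_\alpha]\big)^{\Aut(\alpha)}\longrightarrow\CP_\FX,
\]
is surjective and has the same kernel as $\bigoplus\mathrm{id}\otimes\vartheta$. It therefore induces a canonical isomorphism
\[
\bigoplus_{(F,\alpha)}\big(g_{\alpha*}\CC_\alpha\otimes U_\alpha\big)^{\Aut(\alpha)}\xrightarrow{\ \cong\ }\CP_\FX .
\]
The sums run over the isomorphism classes of special faces.
\end{theorem}

The theorem also holds for mixed Hodge modules (Remark~\ref{rem:hodge}). We explain in \S\ref{ss:2CY} how it yields the generators and relations of \cite{DHS23} when $\FX$ is a stack of objects.

\subsection{Lagrangian cycles}
Theorem~\ref{thm:main} is deduced from a statement about a symplectic representation $V$ of a connected reductive group $G$. Let $\Lambda$ be the set of nilpotent vectors in the zero fibre of the moment map. Let $\sB$ be the vector space with basis the components of $\Lambda$ of dimension $\frac12\dim V$. It contains the subspace $\sC$ of cuspidal cycles (Definition~\ref{def:cusp}), and the subspace $\sI$ spanned by the cycles induced from noncentral cocharacters.

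The weights of $V\oplus\Fg$ define an arrangement in the cocharacter space of a maximal torus, and the Weyl group $W$ acts on it. For each flat $F$, let $\sC_F$ be the space of cuspidal cycles for the action of the centraliser of $F$ on $V^F$. Define $\Ch_F$ and $U_F$ by \S\ref{ss:theta}, where $m_\beta$ is the multiplicity of $\beta$ in $V$ minus twice its multiplicity in $\Fg$.

\begin{theorem}\label{thm:local}
\begin{enumerate}
\item We have $\sB=\sC\oplus\sI$.
\item Hall induction $\big(\bigoplus_F\sC_F\otimes\Q[\Ch_F]\big)^W\to\sB$ is surjective and has the same kernel as $\mathrm{id}\otimes\vartheta$. Thus $\sB\cong\big(\bigoplus_F\sC_F\otimes U_F\big)^W$.
\end{enumerate}
\end{theorem}

The proof occupies \S\S\ref{s:pairs}--\ref{s:localproof}. The Hodge--Riemann relations give a positive definite form on $\sB$. We then relate Hall induction, through this form, to the first-order term of an equivariant restriction map. The functions \eqref{eq:theta} record the iterates of that term.

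\subsection{Freeness for $G$-Higgs bundles and $G$-local systems}
Let $\IC^\circ(\CM_\alpha)$ be the intersection complex of the closure of the locus in $\CM_\alpha$ where the stabiliser has dimension $\dim F$.

\begin{theorem}\label{thm:free}
Suppose that at every closed point $x\in\FX$ the tangent space contains $[\Fg_x,\Fg_x]^{\oplus3}$ as a representation of the identity component of the stabiliser $G_x$. Then $\CC_\alpha=\IC^\circ(\CM_\alpha)$ for all $\alpha$, and $\Upsilon$ is an isomorphism.

In particular, let $G$ be a connected reductive group. Let $\FX$ be the stack of $G$-local systems, or of semistable $G$-Higgs bundles, on a smooth projective curve of genus at least two. Then
\[
\CP_\FX\cong\bigoplus_{P}g_{P*}\IC^\circ(\CM_{L_P}).
\]
Here $P$ runs over the standard parabolic subgroups, $L_P$ is the Levi factor, and $\CM_{L_P}$ is the corresponding moduli space for $L_P$. In the Higgs case we keep the components that induce semistable $G$-Higgs bundles.
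\end{theorem}

For $G=\mathrm{GL}_n$ this is the freeness theorem of \cite{DHS22}. The exponent $3$ cannot be lowered to $2$, as the commuting variety of $\mathfrak{sl}_2$ shows.

\subsection{Generators beyond the linear case}
For 2CY categories the only generators come from simple objects and from commuting varieties. This list does not extend to other groups.

\begin{proposition}\label{prop:SL2}
For $G=\mathrm{SL}_2$, we have $\sC\ne0$ if and only if $V$ is a direct sum of exactly two nontrivial irreducible representations. In that case $\dim\sC=1$.
\end{proposition}

We do not classify all $(G,V)$ with $\sC\neq0$, so in general our generators are less explicit than those of \cite{DHS23}. For a given $(G,V)$, Proposition~\ref{prop:dim} locates the Lagrangian components, and Theorem~\ref{thm:local} then determines $\dim\sC$ recursively.

\subsection{Comparison with earlier work}
The PBW theorem of \cite{DHS23} was extended to symplectic stacks by Bu, Davison, Ib\'a\~nez N\'u\~nez, Kinjo and P\u adurariu \cite{BDIKP} under an orthogonality hypothesis, and by Hennecart and Kinjo \cite{HK} without it. These papers decompose the whole complex $\CA_\FX$ in terms of BPS sheaves and prove purity. They do not give generators and relations, and to our knowledge no presentation was known outside the linear case. Further structure on 2CY Hall algebras is obtained in \cite{HJ,DHKSV}, and Hall induction for cotangent representations is studied in \cite{Gu}.

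Several ideas below are borrowed. The restriction map is a version of the localised coproduct of \cite{Da17}. Its first-order term imitates the classical $r$-matrix of Maulik and Okounkov \cite{MO}, which was related to BPS Lie algebras in \cite{BD}. The use of a definite intersection form on a framed space follows Nakajima \cite{Na}. The sum in \eqref{eq:theta} is an additive analogue of the contravariant form of Schechtman and Varchenko \cite{SV}. Describing relations as a radical is in the spirit of the Gabber--Kac theorem.

\subsection{Standard notations and conventions}
Cohomology has rational coefficients. We write $\HO^*_{G,Z}(X)$ for equivariant cohomology with supports in $Z$, and $e(-)$ for Euler classes. Cocharacters may be rational. Stable points have finite stabilisers. The multiplicative group that scales vector spaces is denoted by $\TT$, and its equivariant parameter by $\hbar$.

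\section{Symplectic representations}\label{s:pairs}

\subsection{Pairs and flats}
A \emph{pair} $(G,V)$ consists of a connected reductive group and a symplectic representation. Let $\mu\colon V\to\Fg^*$ be the quadratic moment map, and let $\Lambda=\Lambda(G,V)$ be the intersection of $\mu^{-1}(0)$ with the nullcone. Fix a maximal torus $T$ with Weyl group $W$, and put $\Ft=X_*(T)\otimes\Q$.

For a nonzero character $\beta$ of $T$, set $m_\beta=\dim V_\beta-2\dim\Fg_\beta$. A \emph{flat} is an intersection of kernels of weights of $V\oplus\Fg$; the space $\Ft$ is itself a flat. The smallest flat is denoted by $\Fz$, and its elements are called \emph{central}. The chambers of a flat are cut out by the hyperplanes that do not contain it. In \eqref{eq:theta} we may use $T$-weights restricted to the flat, because merging weights with equal restrictions does not change the formula.

For $\lambda\in\Ft$ we have the Levi subgroup $L_\lambda$ with Weyl group $W_\lambda$, the parabolic subgroup $P_\lambda$, the fixed space $V^\lambda$, and the subspaces $V_{\lambda>0}$, $\Fg_{\lambda>0}$, etc. Put $n_\lambda=\dim V_{\lambda>0}$. The pair $(L_\lambda,V^\lambda)$ depends only on the smallest flat $F$ containing $\lambda$, and we also write it as $(L_F,V^F)$. Its flats are the flats of $(G,V)$ that contain $\lambda$. Since $V^\lambda\cms L_\lambda\to V\cms G$ is finite, we have $\Lambda\cap V^\lambda=\Lambda(L_\lambda,V^\lambda)$.

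\subsection{The dimension of $\Lambda$}
We recall the stratification of the nullcone \cite{Ke,Ki}. Up to conjugation, a nonzero nilpotent vector has an optimal cocharacter $\lambda\in\Ft$. We scale $\lambda$ so that the lowest weight occurring in the vector is $1$. In this subsection $V_t$ and $\Fg_t$ denote $\lambda$-weight spaces.

Let $V^\circ_{\geq1}$ be the open subset of $V_{\geq1}$ on which $\lambda$ is the scaled optimal cocharacter. A vector of $V_{\geq 1}$ lies in $V^\circ_{\geq1}$ if and only if its component in $V_1$ does, and its stabiliser is then contained in $P_\lambda$. The nonzero nilpotent vectors form finitely many strata $S_\lambda\cong G\times_{P_\lambda}V^\circ_{\geq1}$.

\begin{proposition}\label{prop:dim}
Put $h_t=\dim V_t-\dim\Fg_{t-1}-\dim\Fg_{t+1}$. If $\Lambda\cap S_\lambda$ is nonempty, then $h_t\geq0$ for $-1<t<1$, and $\Lambda\cap S_\lambda$ has pure dimension $\frac12\big(\dim V-\sum_{-1<t<1}h_t\big)$.
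\end{proposition}

\begin{proof}
Let $v\in V^\circ_{\geq1}$ satisfy $\mu(v)=0$, and let $v_1$ be its component in $V_1$. Then $\mu(v_1)=0$, so the action on $v_1$ and the differential $d\mu_{v_1}$ form complexes
\[
\Fg_{t-1}\longrightarrow V_t\longrightarrow(\Fg^*)_{t+1}.
\]
The first map is injective for $t<1$, since the stabiliser of $v_1$ lies in $P_\lambda$. By transposition the second map is surjective for $t>-1$. This proves $h_t\geq0$.

The differential at $v$ of $\mu\colon V_{\geq1}\to(\Fg^*)_{\geq2}$ has associated graded $d\mu_{v_1}$, so it is surjective. Hence $\Lambda\cap S_\lambda$ has dimension
\[
\dim\Fg_{<0}+\dim V_{\geq1}-\dim\Fg_{\geq2}=\dim V_{\geq1}+\dim\Fg_{(0,2)}.
\]
This is the stated number, because $\sum_{-1<t<1}h_t=\dim V-2\dim V_{\geq1}-2\dim\Fg_{(0,2)}$.
\end{proof}

\subsection{Lagrangian cycles}
Let $\TT$ scale $V$ with weight one, and hence $\Fg^*$ with weight two. Set
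\[
\sB^k(G,V)=\HO^{\dim V+2k}_{G\times\TT,\Lambda}(V),\qquad \sB(G,V)=\sB^0(G,V).
\]
By Proposition~\ref{prop:dim} we have $\sB^k=0$ for $k<0$, and $\sB$ has as a basis the components of $\Lambda$ of dimension $\frac12\dim V$. We call them \emph{Lagrangian components}. Forgetting equivariance does not change $\sB$.

\begin{corollary}\label{cor:vanish}
We have $\sB(G,V)=0$ if $V^G\ne0$. The same holds if $G$ is nonabelian and $V$ contains $[\Fg,\Fg]^{\oplus3}$.
\end{corollary}

\begin{proof}
In the first case $\Lambda$ lies in the invariant complement of $V^G$, to which we apply Proposition~\ref{prop:dim}. For the second, $\bigoplus_{n\in\mathbf Z}\Fg_n$ is a graded reductive Lie algebra, so $L_\lambda$ has a dense orbit on $\Fg_1$ by Vinberg's theorem \cite{Vi}. The centre of $G$ acts trivially, so $\dim\Fg_1\leq\dim[\Fg,\Fg]_0$. Therefore $h_0\geq\dim[\Fg,\Fg]_0>0$ on every stratum.
\end{proof}

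\section{Framed reductions}\label{s:framed}

\subsection{Framings}
Let $K$ be a flag variety of a connected reductive group $\Gamma$, and let $G$ act on $K$ through a homomorphism $G\to\Gamma$. Let $\theta$ be an ample $G$-linearised $\Q$-line bundle on $K$. The variety $M=V\times T^*K$ is projective over $M_0=V\times\Lie(\Gamma)^*$, so $\theta$ defines semistability on $M$. Every point above a stable point of $K$ is stable. Stability of a given point is an open condition on $\theta$.

We call $(K,\theta)$ a \emph{framing} of $(G,V)$ if all semistable points of $M$ have finite stabilisers. In that case
\[
Y=\mu_M^{-1}(0)^{\mathrm{ss}}/G
\]
is a smooth symplectic Deligne--Mumford stack of dimension $d=\dim V+2\dim K-2\dim G$. Its coarse space is projective over $Y_0=M_0\cms G$. Write $\pi\colon Y\to Y_0$ for the projection.

\begin{lemma}\label{lem:framing}
There is a pair $(K,\theta_0)$ such that $K$ has a $\theta_0$-stable point and such that, for every $V$, the $\theta$ for which $(K,\theta)$ is a framing are dense in the ample cone.
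\end{lemma}

\begin{proof}
Embed $G$ in some $\mathrm{SL}(R_0)$ and put $R=\End(R_0)\oplus\C$, with the action by left multiplication. The point $[\mathrm{id}:1]\in\PP(R)$ is stable. Let $K$ be the product of $\PP(R)$ and the full flag variety of $G$. Choose $\theta_0$ with a large multiple of $\mathcal O(1)$ on $\PP(R)$.

Suppose that a semistable point has an infinite stabiliser. Passing to a closed orbit, we find a semistable point whose stabiliser in $T$ has a nontrivial identity component $S$. Then $S$ acts trivially on $\theta$ along a component of $K^S$. Only finitely many $S$ and components occur. Because of the full flag variety, each imposes a nontrivial linear condition on $\theta$.
\end{proof}

\subsection{The intersection form}
Let $\TT$ act on the fibres of $T^*K$ with weight two. For $x\in\sB^k$, the class $x\times[K]$ on $M$ is supported in $\mu_M^{-1}(0)$. By Poincar\'e duality on $M$ and on $Y$, it defines a $\TT$-equivariant class $\bar x$ of degree $d+2k$ on $Y$. This class is supported on the compact fibre $\pi^{-1}(0)$. We obtain a $\Q[\hbar]$-bilinear form
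\[
\langle x,y\rangle=(-1)^{d/2}\int_Y\bar x\,\bar y\in\Q[\hbar].
\]

\begin{proposition}\label{prop:positive}
The map $\pi$ is semismall. The form $\langle-,-\rangle$ is positive semidefinite on $\sB$. It is positive definite if $Z\times K$ contains a semistable point for every Lagrangian component $Z$.
\end{proposition}

\begin{proof}
Let $\gamma$ be the Liouville form on $M$, that is, the sum of $\frac12\omega(v,dv)$ and the tautological form. It is invariant and vanishes along the orbits in $\mu_M^{-1}(0)$, so it descends to a primitive of the symplectic form on $Y$.

The form $\gamma$ vanishes on subvarieties of the fibres of $M\to M_0$. Indeed, the $V$-coordinate is constant on such a fibre, and the $T^*K$-coordinate lies in the union of the conormal bundles to the orbits of a suitable Borel subgroup of $\Gamma$.

Next, let $Z\subseteq\mu_M^{-1}(0)$ be an irreducible $G$-stable subvariety lying over one point of $Y_0$, with corresponding closed orbit $O\subseteq M_0$. By the Hilbert--Mumford criterion, each point of $Z$ is conjugate to a point whose limit under some cocharacter $\lambda$ of $T$ lies over $O$. The set $O^\lambda$ is a finite union of $L_\lambda$-orbits. So countably many cases occur, and $Z$ is dominated by some $G\times Z'$, where the limit under $\lambda$ is a morphism from $Z'$ to one fibre of $M\to M_0$. By invariance, $\gamma|_{Z'}$ is the pullback of $\gamma$ along this morphism. Hence $\gamma$ vanishes on $Z'$, and so on $Z$. Thus $\gamma$ vanishes on subvarieties of the fibres of $\pi$.

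Now let $Z\subseteq Y$ be irreducible and closed, with image $S$ and general fibre dimension $f$. Choose a smooth projective alteration $\tilde Z\to Z$. Over a dense open subset of $S$ the map $\tilde Z\to S$ is smooth and proper, and $\gamma$ is a section of the pullback of $\Omega^1_S$. It is constant along the connected components of the fibres, so it is locally pulled back from $S$. The tangent spaces to the fibres therefore lie in the kernel of $d\gamma|_Z$. This gives $f\leq d-\dim Z$, that is, $2f+\dim S\leq d$. So $\pi$ is semismall.

It follows that $\pi_*\Q_Y[d]$ is perverse. The coarse space of $Y$ is rationally smooth, so Poincar\'e duality polarises this Hodge module \cite[Th\'eor\`eme~5.3.1]{Sa}. Its summand supported at $0$ is $\HO^d_{\pi^{-1}(0)}(Y)$, which has as a basis the components of $\pi^{-1}(0)$ of dimension $d/2$. Hence $(-1)^{d/2}$ times the intersection form is positive definite on this space; for smooth varieties see \cite{dCM}. Finally, the nonempty quotients $(Z\times K)^{\mathrm{ss}}/G$, for Lagrangian components $Z$ of $\Lambda$, are distinct such components.
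\end{proof}

\begin{corollary}\label{cor:hbar}
Multiplication by $\hbar$ is injective on $\sB$.
\end{corollary}

\begin{proof}
Use a framing for which $K$ has a stable point. If $\hbar x=0$, then $\hbar\langle x,x\rangle=0$, so $x=0$.
\end{proof}

\section{Hall induction and restriction}\label{s:indres}

\subsection{Induction}
Let $\nu\in\Ft$. Write $q\colon V_{\nu\geq0}\to V^\nu$ for the projection and $\mu^+\colon V_{\nu\geq0}\to(\Fg^*)_{\nu>0}$ for the positive part of $\mu$. For $c\in\sB^k(L_\nu,V^\nu)$, multiply $q^*c$ by the pullback under $\mu^+$ of the Thom class. The product is supported on the $P_\nu$-stable set $\Lambda\cap V_{\nu\geq0}$. As $L_\nu$- and $P_\nu$-equivariant cohomology agree, it gives a class on $G\times_{P_\nu}V_{\nu\geq0}$. Its pushforward to $V$ is
\[
\Ind_\nu c\in\sB^k(G,V).
\]
This depends only on the chamber $\sigma$ that contains $\nu$, and we also write $\Ind_\sigma$. We have $\Ind_{w\nu}(wc)=\Ind_\nu c$ for $w\in W$.

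A superscript $\lambda$ indicates a construction for the pair $(L_\lambda,V^\lambda)$. Induction is associative: $\Ind_\lambda\Ind^\lambda_\nu=\Ind_{N\lambda+\nu}$ for $N\gg0$. Indeed, both sides are pushed forward from the same bundle, and Thom classes multiply. Let $\sI\subseteq\sB$ be the span of the classes $\Ind_\nu c$ with $\nu$ noncentral.

\subsection{Restriction}
Let $i_\lambda\colon V^\lambda\to V$ be the inclusion, and put
\[
\eu_\lambda=(-1)^{\dim\Fg_{\lambda>0}}\prod_{\beta(\lambda)>0}(-\beta)^{\dim V_\beta}.
\]
The cocharacter $\lambda$ is central in $L_\lambda$ and acts trivially on $V^\lambda$. Pulling back along $L_\lambda\times\Gm\to L_\lambda$ therefore gives a map $\tau\colon\sB^*(L_\lambda,V^\lambda)\to\sB^*(L_\lambda,V^\lambda)[z]$. It replaces each weight $\beta$ by $\beta+\beta(\lambda)z$, and it is the identity on $\sB^0$. For $x\in\sB(G,V)$ we define
\[
\Res_\lambda x=\frac{\tau(i_\lambda^*x)}{\tau(\eu_\lambda)}=\sum_{k\geq0}x_kz^{-k},\qquad x_k\in\sB^k(L_\lambda,V^\lambda).
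\]
The same quotient defines $\Res_\lambda$ on classes of higher degree. Put $r_\lambda x=x_0$.

\begin{lemma}\label{lem:modh}
After forgetting $\TT$-equivariance, $i_\lambda^*x=\eu_\lambda\cdot r_\lambda x$. Consequently $x_1=\hbar\,\delta_\lambda x$ for a unique $\delta_\lambda x\in\sB(L_\lambda,V^\lambda)$.
\end{lemma}

\begin{proof}
Choose a Hermitian metric on $V$ that is invariant under a maximal compact subgroup of $L_\lambda$. Define an antilinear map $J$ by $\omega(u,Jv)=(u,v)$. It is equivariant for the compact group and sends the $\lambda$-weight $k$ to $-k$. Consider the real subspace
\[
N=\{v_0+v_++Jv_+\mid v_0\in V^\lambda,\ v_+\in V_{\lambda>0}\}\cong V^\lambda\times V_{\lambda>0}.
\]
On $N$ the $\lambda$-component of $\mu$ is $\sum_{k>0}k\|v_k\|^2$, where $v_+=\sum v_k$ is the weight decomposition. Hence $N\cap\Lambda\subseteq V^\lambda$.

By the Thom isomorphism, the restriction of $x$ to $N$ is the product of the Thom class of $V_{\lambda>0}$ and a class $x'\in\sB(L_\lambda,V^\lambda)$. Restricting further gives $i_\lambda^*x=e(V_{\lambda>0})x'=\pm\eu_\lambda x'$. Thus $\Res_\lambda x$ becomes independent of $z$ when we forget $\TT$-equivariance. The Gysin sequence gives $x_1\in\hbar\sB^0$, and uniqueness is Corollary~\ref{cor:hbar}.
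\end{proof}

Multiplication by $\eu_\lambda$ is injective, as one sees by applying $\tau$. So the lemma shows that $r_\lambda$ depends, up to sign, only on the smallest flat containing $\lambda$. It also shows that $r^\lambda_{\lambda'}r_\lambda=r_{N\lambda+\lambda'}$ for $N\gg0$. Directly from the definition,
\begin{equation}\label{eq:scale}
\delta_{u\lambda}=u^{-1}\delta_\lambda\quad(u>0),\qquad\delta_{-\lambda}=-(-1)^{n_\lambda}\delta_\lambda.
\end{equation}

\begin{definition}\label{def:cusp}
A class $x\in\sB$ is \emph{primitive} if $r_\lambda x=0$ for all noncentral $\lambda$. It is \emph{cuspidal} if moreover $\delta_\lambda x=0$ for all noncentral $\lambda$. Equivalently, $\tau(i_\lambda^*x)$ has degree at most $n_\lambda-2$ in $z$ for all such $\lambda$. We write $\sC=\sC(G,V)$ for the space of cuspidal classes.
\end{definition}

\subsection{The Mackey formula}
For $\nu,\lambda\in\Ft$, put
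\[
\eps(\nu,\lambda)=\prod_{\beta(\nu)>0>\beta(\lambda)}(-1)^{m_\beta},\qquad
\kappa(\nu,\lambda)=\sum_{\beta(\nu)>0,\ \beta(\lambda)\neq0}\frac{m_\beta}{\beta(\lambda)}.
\]
Both depend on $\nu$ only through its chamber.

\begin{proposition}\label{prop:mackey}
For $c\in\sB(L_\nu,V^\nu)$ we have, modulo $z^{-2}$,
\[
\Res_\lambda\Ind_\nu c\equiv\sum_{w\in W_\lambda\backslash W/W_\nu}\eps(w\nu,\lambda)\Big(1-\kappa(w\nu,\lambda)\frac{\hbar}{z}\Big)\Ind^\lambda_{w\nu}\Res^{w\nu}_\lambda(wc).
\]
\end{proposition}

\begin{proof}
Apply equivariant localisation for $\lambda$ to the proper map $G\times_{P_\nu}V_{\nu\geq0}\to V$. The fixed components are indexed by the double cosets. Replacing $(\nu,c)$ by $(w\nu,wc)$, it suffices to treat $w=1$.

This component is the bundle that defines $\Ind^\lambda_\nu$. Its normal bundle is the $\lambda$-moving part of $\Fg_{\nu<0}\oplus V_{\nu\geq0}$. The Thom class restricts to the Thom class for $(L_\lambda,V^\lambda)$ times the Euler class of the moving part of $(\Fg^*)_{\nu>0}$. So the contribution to $i_\lambda^*\Ind_\nu c$ is $\Ind^\lambda_\nu$ applied to
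\[
i_\lambda^*c\cdot\prod_{\beta(\nu)>0,\ \beta(\lambda)\ne0}(\hbar-\beta)^{\dim V_\beta}\Big(\frac{2\hbar+\beta}{-\beta}\Big)^{\dim\Fg_\beta}.
\]
Divide by $\eu_\lambda$ and use $i_\lambda^*c=\eu^\nu_\lambda\Res^\nu_\lambda c$, with $\tau$ understood. The factor that multiplies $\Res^\nu_\lambda c$ becomes
\[
\eps(\nu,\lambda)\prod_{\beta(\nu)>0,\ \beta(\lambda)\ne0}(1-\hbar/\beta)^{\dim V_\beta}(1+2\hbar/\beta)^{\dim\Fg_\beta}.
\]
Its expansion in $z^{-1}$ begins as stated.
\end{proof}

\subsection{Primitive classes}

\begin{lemma}\label{lem:prim}
Every class in $\sB$ is congruent modulo $\sI$ to a primitive class.
\end{lemma}

\begin{proof}
Suppose that $x$ is not primitive. Choose a noncentral $\lambda$ with $c=r_\lambda x\neq0$ whose flat $F$ has maximal dimension. By transitivity of $r$, the class $c$ is primitive. By Proposition~\ref{prop:mackey}, $r_{\lambda'}\Ind_\lambda c=0$ unless $\lambda'$ lies in a conjugate of $F$, and
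\[
r_\lambda\Ind_\lambda c=\sum_{w\in N_W(F)/W_\lambda}\eps(w\lambda,\lambda)\,wc .
\]
Each summand equals $c$, because $wc=r_{w\lambda}x$ and $\eu_{w\lambda}=\eps(w\lambda,\lambda)\eu_\lambda$. Subtracting a multiple of $\Ind_\lambda c$ from $x$ therefore kills $r$ on the conjugates of $F$. It does not change $r$ on any other flat of dimension at least $\dim F$. We repeat this finitely many times.
\end{proof}

\begin{lemma}\label{lem:delta}
Let $x$ be primitive and let $\lambda$ be noncentral. Then $\delta_\lambda x$ is primitive. It vanishes unless $\Fz+\Q\lambda$ is a flat.
\end{lemma}

\begin{proof}
Let $F$ be a flat with $\dim F\geq\dim\Fz+2$. In the definition of $\Res$, replace $\Gm$ by the torus with cocharacter space $F$, and divide by the class $\eu$ of one chamber of $F$. The component of the result in $\sB^1(L_F,V^F)$ is a rational function $\phi$ on $F$. It is homogeneous of degree $-1$ and regular away from the hyperplanes.

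Let $\lambda\in F$ be noncentral and let $\lambda'\in F$ be general. Expanding at $z\lambda+\lambda'$ amounts, up to sign, to applying $\Res_\lambda$ and then $\Res^\lambda_{\lambda'}$. Since $r_\lambda x=0$, we get
\begin{equation}\label{eq:phi}
\phi(z\lambda+\lambda')=\pm\hbar\,r^\lambda_{\lambda'}(\delta_\lambda x)\,z^{-1}+O(z^{-2}).
\end{equation}
A general point $\lambda$ of a hyperplane of $F$ is noncentral. A pole of order $k\geq1$ along that hyperplane would make the left side grow like $z^{k-1}$. So $\phi$ has no poles, and $\phi=0$ by homogeneity.

Now \eqref{eq:phi} gives $r^\lambda_{\lambda'}\delta_\lambda x=0$ for all flats $F$ strictly containing the flat of $\lambda$. If instead $F$ is the flat of $\lambda$, then $\hbar\delta_\lambda x=\pm\phi(\lambda)=0$.
\end{proof}

\section{Cuspidal classes -- Proof of Theorem~\ref{thm:local}}\label{s:localproof}

\subsection{Induction and the intersection form}

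\begin{proposition}\label{prop:adjoint}
Suppose that $\Fz=0$. There is a framing for which $\langle-,-\rangle$ is positive definite on $\sB$ and the following hold.
\begin{enumerate}
\item The space $\sC$ is orthogonal to $\sI$.
\item If $x$ is primitive and $\lambda\neq 0$ spans a flat, then $\langle x,\Ind_\lambda\delta_\lambda x\rangle\leq0$, with equality only if $\delta_\lambda x=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: choice of the framing and of an auxiliary representation.}
Take $(K,\theta_0)$ as in Lemma~\ref{lem:framing}. Let $\lambda$ be one of the finitely many indivisible integral cocharacters that span a flat. Since $K$ has a stable point, $\lambda$ acts on $\theta_0$ with weights of both signs along the components of $K^\lambda$.

Choose a character $\chi$ of $L_\lambda$ with $\chi(\lambda)>0$, and a representation $R$ of $L_\lambda/\lambda(\Gm)$ such that $\PP(R)$ has a stable point. Let $K'$ be a component of $K^\lambda$ with the appropriate sign. The GIT quotient of $(\chi\otimes\Sym^NR)\times K'$ by $\lambda(\Gm)$ is then $\PP(\Sym^NR)\times K'$. It is polarised by $\theta'+s\mathcal O(1)$, where $\theta'$ and $s>0$ are independent of $N$. On the Veronese image of $\PP(R)\times K'$ this polarisation is $\theta'+sN\mathcal O(1)$. So $(\chi\otimes\Sym^NR)\times K'$ has an $L_\lambda$-stable point for large $N$.

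Let $E$ be a representation of $G$ that contains all these representations of Levi subgroups and has $E_{\lambda>0}\ne0$ for every $\lambda\neq0$. Put $\hat V=V\oplus E\oplus E^*$. Perturb $\theta_0$ to a $\theta$ such that $(K,\theta)$ is a framing of $(G,\hat V)$, and hence of $(G,V)$. We do this so that the finitely many chosen points stay stable. Then the form on $\sB(G,V)$ is positive definite. Writing $E_j$ for the $\lambda$-weight spaces of $E$, we also have:
\begin{itemize}
\item[$(*)$] if $\lambda\neq0$ spans a flat, there are $j>0$ and a component $K'$ of $K^\lambda$ such that $E_j\times K'$ contains an $L_\lambda$-stable point.
\end{itemize}

\emph{Step 2: two classes.}
Let $\Gm$ act with weight $1$ on $E$ and weight $-1$ on $E^*$. Then $(G\times\Gm,\hat V)$ is a pair. Fix a primitive $x\in\sB(G,V)$, a nonzero $\lambda\in\Ft$, and a class $c\in\sB(L_\lambda,V^\lambda)$. Put $a_+=\dim E_{\lambda>0}$ and $a_-=\dim E_{\lambda\leq0}$. For $\nu=(\lambda,-\eta)$ with $\eta>0$ small, we have
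\[
\hat V^\nu=V^\lambda,\qquad\hat V_{\nu>0}=V_{\lambda>0}\oplus E_{\lambda>0}\oplus(E_{\lambda\leq0})^*.
\]
Define two classes in $\sB(G\times\Gm,\hat V)$ by
\[
X=x\times[E],\qquad y=\Ind_\nu c .
\]

Let $\hat Y$ be the framed reduction of $\hat V$ by $G$, of dimension $\hat d$. The group $\Gm\times\TT$ acts on it, and $X$ and $y$ give equivariant classes $\bar X$ and $\bar y$ of degree $\hat d$. A vector in the supports of both $X$ and $y$ is conjugate to a point of $\Lambda(L_\lambda,V^\lambda)\times V_{\lambda>0}\times E_{\lambda>0}$, so it is $G$-nilpotent. Thus $\bar X\bar y$ has compact support. Its integral is a polynomial of degree zero in $\hbar$ and the parameter $z$ of $\Gm$, and so it is a constant.

\emph{Step 3: localisation.}
The $\Gm$-fixed locus in $\hat Y$ is a disjoint union indexed by the cocharacters $\xi=(\lambda',1)$, taken modulo $W$, and the components $K'$ of $K^{\lambda'}$. The corresponding piece is the framed reduction $Y'$ of $(L_{\lambda'},\hat V^\xi)$ with framing $(K',\theta)$. Here we use that a $\xi$-fixed point is $G$-semistable if and only if it is $L_{\lambda'}$-semistable. This holds because $\xi$ normalises Kempf's optimal parabolic \cite{Ke}. Let $\langle-,-\rangle_{\xi,K'}$ be the form on $Y'$. The sets $\Lambda(L_{\lambda'},\hat V^\xi)$ and $\Lambda(L_{\lambda'}\times\Gm,\hat V^\xi)$ coincide, so this form applies to the coefficients of $\Res_\xi X$ and $\Res_\xi y$.

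Let $N$ be the normal bundle of $K'$ in $K$. The normal bundle of $Y'$ has class
\[
\hat V^\mov+N+N^*-\Fg^\mov-\Fg^{*\mov},
\]
where $\TT$ acts with weight one on $\hat V$ and with weight two on $N^*$ and $\Fg^*$. The excess intersection formula gives
\[
\bar X|_{Y'}\cdot e(\Fg^{*\mov})=\overline{i_\xi^*X}\cdot e(N^*),
\]
and likewise for $y$. So the contribution of $Y'$ to $\int_{\hat Y}\bar X\bar y$ is the integral of $\overline{\Res_\xi X}\cdot\overline{\Res_\xi y}$ times
\[
\frac{\eu_\xi^2}{e(\hat V^\mov)}\cdot\frac{e(\Fg^\mov)}{e(\Fg^{*\mov})}\cdot\frac{e(N^*)}{e(N)}.
\]
The weights of $\hat V^\mov$ and of $\Fg^\mov$ come in opposite pairs. Hence the three factors are
\[
(-1)^{n_\xi}+O(z^{-2}),\qquad 1+O(z^{-2}),\qquad(-1)^{\operatorname{rk}N}+O(z^{-1}),
\]
and the last one equals $1$ if $\lambda'=0$. The total sign is $(-1)^{(\hat d-\dim Y')/2}$.

For $\xi=(0,1)$, the piece $Y'$ is the framed reduction of $(G,V)$. A direct computation for $X$, and Proposition~\ref{prop:mackey} for $y$, give modulo $z^{-2}$
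\[
\Res_\xi X\equiv\Big(1-(a_++a_-)\frac\hbar z\Big)x,\qquad
\Res_\xi y\equiv(-1)^{a_-}\Big(1-(a_+-a_-)\frac\hbar z\Big)\Ind_\lambda c .
\]
For $\lambda'\ne0$, primitivity of $x$ gives
\begin{equation}\label{eq:deltaX}
r_\xi X=0,\qquad\delta_\xi X=(-1)^{\dim E_{\xi<0}}\,\delta_{\lambda'}x\times[E^\xi].
\end{equation}
The coefficient of $z^{-1}$ in the sum of all contributions is zero by Step 2. Therefore
\begin{equation}\label{eq:loc}
2a_+(-1)^{a_-}\langle x,\Ind_\lambda c\rangle=\sum_{\lambda'\neq0\bmod W}\ \sum_{K'}\langle\delta_\xi X,r_\xi y\rangle_{\xi,K'}.
\end{equation}
If $x$ is cuspidal, the right side vanishes. Since $a_+>0$, this proves (1).

\emph{Step 4: signs.}
Suppose that $\lambda$ spans a flat $F$, and take $c=\delta_\lambda x$. This class is primitive by Lemma~\ref{lem:delta}. Expand $r_\xi y$ by Proposition~\ref{prop:mackey}. Only the terms with $\lambda'\in wF$ survive. Conjugating such a term by $w^{-1}$, we may rewrite the right side of \eqref{eq:loc} as a sum over all nonzero $\lambda'\in F$, keeping only $w=1$.

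If $E^\xi=0$, then $\lambda$ acts trivially on $\hat V^\xi\times T^*K'$, so $Y'$ is empty. Otherwise $\lambda'=-\lambda/j$ and $E^\xi=E_j$ for some $j\neq0$.

If $j<0$, the term of $r_\xi y$ is $\pm c\times[E_j^*]$. Its support meets that of $\delta_\xi X$ only at points fixed by $\lambda$. These give unstable points, so the contribution is zero.

If $j>0$, the term of $r_\xi y$ is $\eps(\nu,\xi)\,c\times[E_j]$. The weights that are positive on $\nu$ and negative on $\xi$ are those of $V_{\lambda>0}\oplus E_{>j}\oplus(E_{\lambda\leq0})^*$, together with roots, which do not affect the sign. So
\[
\eps(\nu,\xi)=(-1)^{n_\lambda+\dim E_{>j}+a_-}.
\]
By \eqref{eq:scale} and \eqref{eq:deltaX} we have $\delta_\xi X=-j(-1)^{n_\lambda+\dim E_{>j}}\,c\times[E_j]$. Equation \eqref{eq:loc} becomes
\[
2a_+\langle x,\Ind_\lambda c\rangle=-\sum_{j>0}\sum_{K'}j\,\big\langle c\times[E_j],\,c\times[E_j]\big\rangle_{\xi,K'}.
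\]
By Proposition~\ref{prop:positive}, every pairing on the right is nonnegative. The pairing singled out by $(*)$ is positive unless $c=0$, since $Z\times E_j\times K'$ then contains a stable point for every component $Z$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}(1)]
Dividing $G$ by the torus with cocharacter space $\Fz$ changes none of $\sB$, $\sC$ and $\sI$. So we may assume that $\Fz=0$. Proposition~\ref{prop:adjoint}(1) gives $\sC\cap\sI=0$.

Let $\lambda\neq 0$ span a flat, and let $c\in\sB(L_\lambda,V^\lambda)$ be primitive. Put
\[
b_\lambda(c)=\Ind_\lambda c-(-1)^{n_\lambda}\Ind_{-\lambda}c\in\sI.
\]
This class is primitive. Indeed, by Proposition~\ref{prop:mackey}, only restrictions $r_{\lambda'}$ to conjugates of the line $\Q\lambda$ can be nonzero. For these the two sums cancel term by term, since $\eps(-w\lambda,\lambda')=(-1)^{n_\lambda}\eps(w\lambda,\lambda')$.

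Let $x\in\sB$. By Lemma~\ref{lem:prim}, we may change $x$ modulo $\sI$ so that it is primitive. Subtracting an orthogonal projection, we may also assume that it is orthogonal to all the classes $b_\lambda(c)$. By \eqref{eq:scale},
\[
b_\lambda(\delta_\lambda x)=\Ind_\lambda\delta_\lambda x+\Ind_{-\lambda}\delta_{-\lambda}x .
\]
Proposition~\ref{prop:adjoint}(2) now forces $\delta_\lambda x=0$ whenever $\lambda$ spans a flat. By Lemma~\ref{lem:delta}, $x$ is cuspidal.
\end{proof}

\subsection{The relations}
Put $\sF=\bigoplus_F\sC_F\otimes\Q[\Ch_F]$. We write its elements as $u=\sum_\sigma c_\sigma\otimes\sigma$, where $\sigma$ runs over the chambers of all flats. We abbreviate $\mathrm{id}\otimes\vartheta$ to $\vartheta$. For a noncentral $\lambda$, define elements of $\sF^\lambda$ by
\[
u^0_\lambda=\sum\eps(\sigma,\lambda)\,c_\sigma\otimes\sigma_\lambda,\qquad
u^1_\lambda=\sum\eps(\sigma,\lambda)\kappa(\sigma,\lambda)\,c_\sigma\otimes\sigma_\lambda.
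\]
These sums run over the chambers of the flats containing $\lambda$, and $\sigma_\lambda$ is the chamber for $(L_\lambda,V^\lambda)$ that contains $\sigma$.

\begin{lemma}\label{lem:comb}
Suppose that $u$ has no component on the flat $\Fz$. Then $\vartheta(u)=0$ if and only if $\vartheta^\lambda(u^0_\lambda)=\vartheta^\lambda(u^1_\lambda)=0$ for all noncentral $\lambda$.
\end{lemma}

\begin{proof}
We may work on one flat $F\neq\Fz$. Let $\lambda\in F$ and put $e_\lambda=\prod_{\beta(\lambda)>0}\beta^{m_\beta}$. An independent set of forms vanishing on $\lambda$ stays independent when we add one form that does not vanish on $\lambda$. Hence, for general $v\in F$,
\[
\frac{\vartheta_\sigma}{e_\lambda}(z\lambda+v)=\eps(\sigma,\lambda)\Big(1+\frac{\kappa(\sigma,\lambda)}{z}\Big)\vartheta^\lambda_{\sigma_\lambda}(v)+O(z^{-2}).
\]
This proves the direct implication.

For the converse, fix a chamber $\sigma_0$ of $F$ and put $f=\vartheta(u)/\prod_{\beta\in\Delta_{\sigma_0}}\beta^{m_\beta}$. Each coordinate of $f$ is a function on $F/\Fz$ with two properties. It is a linear combination of fractions $\prod_{\beta\in J}\beta^{-1}$ with $J$ independent, and it is $O(z^{-2})$ at $z\lambda+v$ for every $\lambda\neq0$.

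We show by induction on the dimension that such a function $f$ vanishes. In dimension one, $f=a+b/\beta$ and the claim is clear. In higher dimension, the restriction of $\beta f$ to $\ker\beta$ has the same two properties, so it is zero. Thus $f$ has no poles. A polynomial that is $O(z^{-2})$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}(2)]
We use induction on $\dim\Ft/\Fz$. Part (1), the induction hypothesis and associativity show that $\Ind\colon\sF\to\sB$ is surjective. Since this map is $W$-invariant, it is also surjective on $\sF^W$.

Let $u\in\sF^W$, and write $u=c+u'$, where $c\in\sC$ is the component on $\Fz$. Then $\Ind(u)=c+\Ind(u')$ with $\Ind(u')\in\sI$. By part (1), $\Ind(u)=0$ if and only if $c=0$ and $\Ind(u')$ is cuspidal.

Apply Proposition~\ref{prop:mackey} to a term $c_\sigma\otimes\sigma$ of $u'$ on a flat $F$. The summands with $\lambda\notin wF$ are $O(z^{-2})$, because $c_\sigma$ is cuspidal. If $\lambda\in wF$, the double coset is the coset $W_\lambda w$, and $\Res^{w\sigma}_\lambda$ is the identity. Summing over $\sigma$ and using the invariance of $u'$, we obtain
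\[
\Res_\lambda\Ind(u')\equiv\frac{|W|}{|W_\lambda|}\Big(\Ind^\lambda(u'^{\,0}_\lambda)-\frac\hbar z\Ind^\lambda(u'^{\,1}_\lambda)\Big)\pmod{z^{-2}}.
\]
The elements $u'^{\,0}_\lambda$ and $u'^{\,1}_\lambda$ are $W_\lambda$-invariant. By the induction hypothesis, $\Ind(u')$ is cuspidal if and only if $\vartheta^\lambda$ kills both of them for every noncentral $\lambda$. By Lemma~\ref{lem:comb}, this is equivalent to $\vartheta(u')=0$. Finally $\vartheta(c)=c$, so $\Ind(u)=0$ if and only if $\vartheta(u)=0$.
\end{proof}

\section{The BPS algebra sheaf -- Proof of Theorem~\ref{thm:main}}\label{s:global}

\subsection{Local models}
Let $x\in\FX$ be a closed point. In this section its reductive stabiliser $G$ may be disconnected. The tangent space $V$ at $x$ is a symplectic representation of $G$. Versions of the next result are in \cite{HL,Pa}, and in \cite{Da21} for 2CY categories. We include a proof of the form that we need.

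\begin{proposition}\label{prop:model}
The pointed derived stacks $(\FX,x)$ and $(\mu^{-1}(0)/G,0)$ have a common \'etale neighbourhood that is pulled back from the good moduli space on both sides. Here $\mu^{-1}(0)$ is the derived zero locus.
\end{proposition}

\begin{proof}
By \cite{AHR} and \cite[\S4.2]{HL}, \'etale locally over $\CM$ we may write $\FX=Z/G$. Here $Z$ is the derived zero locus of an equivariant map $s\colon D\to\Fg^*$ on a smooth affine $G$-variety $D$. The point $x$ corresponds to a fixed point $o$ with $T_oD=V$, $s(o)=0$ and $ds_o=0$.

Closed forms on $Z/G$ are computed by the Hodge-completed Cartan complex \cite{Ye}. It consists of the invariants in the algebra generated over the forms on $D$ by elements $\xi\in\Fg$, $d\xi$ and $c\in\Fg^*$, of total degrees $-1$, $0$ and $2$. The total differential sends $\xi$ to $d\xi+s(\xi)$. The substitution $\xi\mapsto0$, $d\xi\mapsto-s(\xi)$ is therefore a chain map to the Cartan complex of the formal completion $\hat D$ at $o$.

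The symplectic form has total degree two and Hodge weight at least two, where $d\xi$, $c$ and one-forms on $D$ have weight one. So its image has the shape $\omega_D+\langle As,c\rangle$. Here $\omega_D$ is an invariant formal two-form and $A\colon\hat D\to\End(\Fg^*)$ is equivariant. Nondegeneracy at $x$ says that $\omega_D$ and $A$ are invertible at $o$. Closedness says that $\omega_D$ is closed with moment map $\pm As$, and we absorb the sign in $A$. The equivariant formal Darboux theorem then gives an equivariant formal isomorphism $\varphi$ from $\hat D$ to the completion of $V$, with $As=\mu\circ\varphi$.

Modules of covariants are finite over $\mathcal O(D)^G$, so this is a polynomial equation for $(A,\varphi)$ over $D\cms G$. By Artin approximation it has a solution on an \'etale neighbourhood that agrees with the formal one to first order. After shrinking, $A$ is invertible, and $\varphi$ is strongly \'etale by Luna's fundamental lemma. Then $Z=\varphi^{-1}(\mu^{-1}(0))$.
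\end{proof}

\subsection{Costalks and semisimplicity}
Write $V=V^G\oplus V'$. The model for $\CM$ is a product $V^G\times\CM'$, and all the sheaves that we consider are locally pulled back from $\CM'$. The subspaces $V^G\times\{0\}$ glue to the Luna stratification of $\CM$. If $S$ is the stratum through $x$, put
\[
\Fm_x(\mathcal K)=\HO^{\dim S}(i_x^!\mathcal K).
\]
This functor is left exact on perverse sheaves constructible for the stratification. It sends $\IC(S',\mathcal L)$ to $\mathcal L_x$ if $S'=S$, and to zero otherwise.

By base change, $\HO^k(i_x^!\CA_\FX)$ is the $G$-equivariant Borel--Moore homology of $\Lambda(G^\circ,V')$ in degree $\dim V-k$. By Proposition~\ref{prop:dim} it vanishes for $k<\dim S$. So $\CA_\FX$ has no negative perverse cohomology, and
\begin{equation}\label{eq:costalk}
\Fm_x(\CP_\FX)=\Fm_x(\CA_\FX)=\sB(G^\circ,V')^G .
\end{equation}
The next lemma can also be obtained from the purity results of \cite{BDIKP,HK}.

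\begin{lemma}\label{lem:ss}
The perverse sheaf $\CP_\FX$ is a direct sum of intersection complexes of local systems with finite monodromy on the strata.
\end{lemma}

\begin{proof}
The local systems \eqref{eq:costalk} are permutation local systems. It therefore suffices to prove semisimplicity in each local model. We may assume that $G$ is connected, since the complex for $G$ is a summand of a finite direct image of the complex for $G^\circ$.

Choose a framing of $(G,V)$ for which $K$ has a stable point. The stack $(\mu^{-1}(0)\times K)^{\mathrm{ss}}/G$ is smooth over $\mu^{-1}(0)/G$ and closed in $Y$. Pullback and pushforward give a morphism $\CA_\FX\to\pi_*\Q_Y[d]$ on $Y_0$, in which $\CM$ is closed. The target is perverse and semisimple, by Proposition~\ref{prop:positive} and the decomposition theorem.

At a point $x'$ of a stratum $S$, this morphism sends the basis of $\Fm_{x'}(\CP_\FX)$ to the classes of distinct irreducible substacks of $\pi^{-1}(x')$ of dimension $(d-\dim S)/2$. For general $x'\in S$ the fibre has at most this dimension, so these classes are independent. Hence the kernel of $\CP_\FX\to\pi_*\Q_Y[d]$ has no simple subobject, and it is zero.
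\end{proof}

\subsection{Cuspidal sheaves}\label{ss:cuspsheaf}
The identification \eqref{eq:costalk} is canonical: it sends a component of $p^{-1}(x)$ to its tangent cone in $V$. Definition~\ref{def:cusp} involves only these cones, the tangent cone of the whole fibre, and the action of $G\times\TT$. So the subspace $\sC(G^\circ,V')^G$ of $\Fm_x(\CP_\FX)$ does not depend on the local model. The product structure of the model shows that it is locally constant along the strata.

Now let $(F,\alpha)$ be a special face, and let $y$ be a closed point of $\FX_\alpha$, with stabiliser $G_y$ and slice $V'_y$. The space $F$ embeds in the smallest flat $\Fz_y$ of $(G_y^\circ,V'_y)$. Using Lemma~\ref{lem:ss}, we define $\CC_\alpha\subseteq\CP_{\FX_\alpha}$ to be the direct summand with
\[
\Fm_y(\CC_\alpha)=\begin{cases}\sC(G_y^\circ,V_y')^{G_y}&\text{if }F=\Fz_y,\\0&\text{otherwise.}\end{cases}
\]
It is $\Aut(\alpha)$-equivariant. If $F\ne\Fz_y$, every class at $y$ is induced from the larger face $\Fz_y$. Together with Theorem~\ref{thm:local}(1), this shows that $\CC_\alpha$ is complementary to the images of the inductions from larger faces.

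\begin{proof}[Proof of Theorem~\ref{thm:main}]
The maps $g_\alpha$ are finite. So the source and the target of $\Upsilon$ are semisimple, and it suffices to prove the assertions after applying $\Fm_x$ for each $x$.

Stacks of graded and filtered points are compatible with the charts of Proposition~\ref{prop:model} \cite{BHIK}. In the local model, the stack of filtered points for $\nu$ is the derived zero locus of $\mu$ on $V_{\nu\geq0}$, modulo $P_\nu$. Thus, on costalks, Hall induction is the map $\Ind_\nu$ of \S\ref{s:indres}. If $G$ is disconnected, it is followed by a sum over $G/G^\circ L_\nu$.

Put $\tilde W=N_G(T)/T$. The points $y\in\CM_\alpha$ above $x$, taken modulo $\Aut(\alpha)$, correspond to the $\tilde W$-orbits of subspaces $F\subseteq\Ft$ of type $\alpha$. The stabiliser of $y$ in $\Aut(\alpha)$ is $N_{\tilde W}(F)/Z_{\tilde W}(F)$. We have $F=\Fz_y$ exactly when $F$ is a flat of $(G^\circ,V')$, and every flat defines a special face.

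If $(V'^F)^{L_F}\neq0$, the stratum through $y$ has larger dimension than the stratum through $x$. Then $y$ contributes nothing to $\Fm_x$, in agreement with Corollary~\ref{cor:vanish}. Otherwise it contributes $\Fm_y$. Hence $\Fm_x$ of the source of $\Upsilon$ is
\[
\Big(\bigoplus_{F\text{ flat}}\sC_F\otimes\Q[\Ch_{\alpha(F)}]\Big)^{\tilde W}.
\]
The chambers in $\Ch_{\alpha(F)}$ refine those in $\Ch_F$. The virtual ranks $m_\beta$ are constant on $\FX_\alpha$, so they can be computed at $y$. Both induction and $\vartheta$ therefore factor through $\Q[\Ch_F]$, and $U_{\alpha(F)}=U_F$.

On each orbit of flats, $\Fm_x(\Upsilon)$ is a positive multiple of the map in Theorem~\ref{thm:local}(2). The kernel in that theorem is a direct sum over these orbits, so the multiples do not affect it. We conclude by taking invariants under $\tilde W/W$.
\end{proof}

\begin{remark}\label{rem:hodge}
With the shift by $\vdim\FX$ replaced by the corresponding Tate twist, $\CP_\FX$ and the Hall inductions lift to mixed Hodge modules; see \cite[\S5]{BDIKP} for this formalism on stacks. The embedding in the proof of Lemma~\ref{lem:ss} shows that $\CP_\FX$ is pure of weight zero. Its local systems are spanned by cycle classes, so $\CC_\alpha$ is a Hodge submodule. Since the forgetful functor to perverse sheaves is exact and faithful, Theorem~\ref{thm:main} holds for mixed Hodge modules.
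\end{remark}

\section{Examples and applications}

\subsection{Freeness}
Suppose first that $G$ is a torus and $V^G=0$. Then $\Lambda$ is the union of the subspaces $V_{\sigma>0}$ for $\sigma\in\Ch_\Ft$. These are distinct Lagrangian components, and $[V_{\sigma>0}]=\Ind_\sigma[0]$. So, by Theorem~\ref{thm:local}(1) and Corollary~\ref{cor:vanish}, a pair whose group is a torus has nonzero cuspidal classes only if $V=0$.

It also follows that the functions $\vartheta_\sigma$ are linearly independent whenever all $m_\beta$ are nonnegative and each hyperplane is the kernel of some $\beta$ with $m_\beta>0$. To see this, apply Theorem~\ref{thm:local}(2) to the torus representation with multiplicities $m_\beta$.

\begin{proof}[Proof of Theorem~\ref{thm:free}]
The hypothesis passes to the stacks $\FX_\alpha$. By Corollary~\ref{cor:vanish} and the discussion above, $\Fm_y(\CC_\alpha)$ is nonzero exactly when $G_y^\circ$ is the torus with cocharacter space $F$ and $V'_y=0$. It is then spanned by the fundamental class. Such points are dense in the locus where $\dim G_y=\dim F$, so $\CC_\alpha=\IC^\circ(\CM_\alpha)$.

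If a nonzero weight $\beta$ occurs at a closed point, then $\dim V_\beta\geq3\dim\Fg_\beta$, so $m_\beta>0$. Hence $\vartheta$ is injective and $\Upsilon$ is an isomorphism.

Now consider a semisimple local system, or a polystable Higgs bundle, on a curve of genus $g\geq2$. Its adjoint object has the trivial object with fibre $\Fg_x$ as a $G_x$-equivariant summand. The tangent space is the first (hyper)cohomology of the adjoint object, so it contains $\Fg_x^{\oplus2g}$.

The faces that contribute consist of a Levi subgroup $L$, the cocharacter space of its centre, and a component of the moduli stack for $L$. Their chambers are the parabolic subgroups with Levi factor $L$. The group $N_G(L)/L$ permutes these freely. Taking invariants therefore leaves one summand for each conjugacy class of parabolic subgroups.
\end{proof}

\subsection{Groups of semisimple rank one}

\begin{proof}[Proof of Proposition~\ref{prop:SL2}]
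If $V=0$, then $\dim\sB=1$. Otherwise the strata $S_\lambda$ correspond to the positive weights $k$ of $V$, and the positive root has $\lambda$-weight $2/k$. We apply Proposition~\ref{prop:dim}.

For $k=1$, a Lagrangian component requires $V^T=0$. Then $V$ is a sum of $N$ irreducible representations of odd highest weight. On $V_{\lambda>0}$ the moment map is a nondegenerate quadratic form in the $N$ coordinates of weight one. This gives no Lagrangian component if $N=1$, two if $N=2$, and one if $N\geq3$.

For $k\geq2$, the moment map vanishes on $V_{\geq1}$. The stratum is Lagrangian if and only if exactly two weights of $V$, counted with multiplicity, have absolute value less than $k$. This happens in two cases. Either $k=2$ and $V=(\Sym^a\C^2)^{\oplus2}$ with $a\geq2$ even, or $k=3$ and $V=\Sym^a\C^2$ with $a\geq3$ odd.

If $V^T\neq0$, then $\sI=0$ by Corollary~\ref{cor:vanish}. If $V^T=0$, then $\sI\cong U_\Ft^W$. Let $t$ be the fundamental weight. The space $U_\Ft$ is spanned by two functions $t^m(1\pm\kappa/t)$, where $\kappa=\sum_{k>0}\dim V_k/k-1$. We have $\kappa\neq0$ unless $V=\C^2$, in which case $\sB=0$. So $\dim\sI=1$ in all other cases with $V^T=0$. Comparing dimensions proves the proposition.
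\end{proof}

New relations also occur. Let $G=\mathrm{GL}_2$ and $V=T^*\Sym^2\C^2$. There are four chambers $\sigma_1,\dots,\sigma_4$ in $\Ft$ with $t_1>t_2$. On them the forms $(t_1,t_1+t_2,t_2)$ have signs $(+++)$, $(++-)$, $(+--)$ and $(---)$ respectively. Symmetrising \eqref{eq:theta} gives exactly one relation,
\[
\Ind_{\sigma_1}[0]+\Ind_{\sigma_2}[0]=\Ind_{\sigma_3}[0]+\Ind_{\sigma_4}[0].
\]
This agrees with the fact that $\Lambda$ consists of the conormal varieties to three orbits.

\subsection{2-Calabi--Yau categories}\label{ss:2CY}
Let $\FX$ be the symplectic stack of objects of a 2CY Abelian category. A face is a tuple of classes $(a_1,\dots,a_n)$, with $F=\Q^n$ and $\FX_\alpha=\prod\FX_{a_i}$. The weights are the forms $t_i-t_j$, with multiplicities $-(a_i,a_j)$. Each ordering of the coordinates determines a chamber, and Hall induction is the iterated Hall product.

The local pairs are products of pairs attached to Ext-quivers. By Theorem~\ref{thm:local}(1), the cuspidal space of a product of pairs is the tensor product of their cuspidal spaces. So the generators are determined by the following statement, whose proof uses the crystal argument of Lusztig and Bozec \cite{Lu,Bo}.

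\begin{proposition}\label{prop:quiver}
Let $Q$ be a connected quiver and let $\mathbf d$ be a dimension vector with full support. Let $G=\mathrm{GL}_{\mathbf d}$, and let $V$ be the complement of the invariants in $T^*\mathrm{Rep}(Q,\mathbf d)$. Then $\sC\ne0$ if and only if $Q$ has one vertex and either $\mathbf d=1$ or $Q$ has exactly one loop. In these cases $\dim\sC=1$.
\end{proposition}

\begin{proof}
Suppose that $Q$ has at least two vertices. For a nilpotent module $N$ over the preprojective algebra and a vertex $i$, let $\epsilon_i(N)$ be the dimension of its largest quotient supported at $i$. Given a Lagrangian component $Z$, choose $i$ such that the generic value $l$ of $\epsilon_i$ on $Z$ is positive. Let $\lambda$ be the noncentral cocharacter that describes extensions $0\to N'\to N\to N''\to0$ with $N''$ of dimension $l$ and supported at $i$.

Where $\epsilon_i(N')=0$, we have $\mathrm{Hom}(N',N'')=0$. There the linear map $\mu^+$ on $V_{\lambda>0}$ is surjective, and $N'$ is determined by $N$. A dimension count shows that $Z$ comes from a Lagrangian component $Z'$ for $(L_\lambda,V^\lambda)$. Moreover $\Ind_\lambda[Z']-[Z]$ is a combination of components with $\epsilon_i>l$. Descending induction on $l$ gives $\sB=\sI$.

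Now let $Q$ have one vertex. The case $\mathbf d=1$ is clear, so let $\mathbf d>1$. With no loops, $\Ind_\lambda[0]=\pm\mathbf d!\,[0]$ for regular $\lambda$, so $\sC=0$. With one loop, $\Lambda$ is irreducible of dimension $\mathbf d^2-1$ \cite{Ba}, and $\sI=0$ by Corollary~\ref{cor:vanish}. With more loops, $\sB=0$ by the same corollary.
\end{proof}

Thus the cuspidal sheaves are the intersection complexes of the strata of simple objects, and of the strata of objects $S^{\oplus l}$ with $S$ simple and $\dim\mathrm{Ext}^1(S,S)=2$. These are the generators of \cite{DHS23}.

By Theorem~\ref{thm:main}, the relations among words in generators of classes $a_1,\dots,a_n$ are given by $\ker\vartheta$, which depends only on the integers $(a_i,a_j)$ for $i\neq j$. The generator of a real class is the constant sheaf on a point. So only the part of $\ker\vartheta$ that is invariant under permutations of equal real letters matters.

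Form a quiver without loops as follows. Take one vertex for each distinct real class among the $a_i$, with dimension equal to its multiplicity, and one vertex of dimension one for each remaining letter. Join distinct vertices by $-(a_i,a_j)$ edges. By Theorem~\ref{thm:local} and Proposition~\ref{prop:quiver}, this invariant part of $\ker\vartheta$ is the space of relations among the words that span $\sB$ for this quiver. For quivers without loops, Lusztig's theorem identifies these relations, after the sign twist, with the Serre ideal; see \cite{He} for the statement for the Hall product. This is the presentation of \cite[Theorem~1.1]{DHS23}.

\end{document}
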